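\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\numberwithin{equation}{section}
\DeclareMathOperator{\E}{\mathbb{E}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Log}{Log}
\def\P{\mathbb{P}}
\def\R{\mathbb{R}}
\def\T{\mathsf{T}}
\def\e{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}[theorem]{Assumption}

\title[A sharp criterion for concentration]{Random graphs and sums of low-rank matrices: a sharp criterion for concentration}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine, up to absolute constants, how well a random graph with arbitrary edge probabilities concentrates around its expectation. This follows from a two-sided estimate for every centered sum $X$ of independent $n\times n$ random matrices of bounded rank. For $p\ge\log n$, the $L^p$ norm of $\|X\|$ is comparable to the largest $L^p$ norm of $Xy$ or $X^\T y$ over deterministic unit vectors $y$, plus that of the largest summand. Nothing is assumed about the distributions, and no logarithm is lost. We deduce a formula for the expected norm of any matrix with independent centered entries, which contains the conjecture of Lata{\l}a and \'Swi\k{a}tkowski, and the Bai--Yin rate for sample covariance matrices under exactly four moments. The proof combines color coding, a factorization obtained from a local maximum, and a perceptron argument.
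\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Spectral methods in statistics rely on a random matrix being close to its expectation in the operator norm. There are many sufficient conditions for this. Conditions that are also necessary have been available only for special distributions. This paper gives one for all sums of independent matrices of bounded rank, a class that includes adjacency matrices, graph Laplacians and sample covariance matrices.

\subsection{Which random graphs concentrate?}

Let $A$ be the adjacency matrix of a random graph on $n$ vertices with independent edges, and let $\bar A=\E A$. Le, Levina and Vershynin \cite{LLV15,LLV17} studied the case where all edge probabilities are at most $d/n$. They showed that irregular degrees are then the only obstacle to concentration, and that regularization removes it. For the stochastic block model much finer results are now known; see \cite{SZ,DM}.

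For general edge probabilities there are other obstacles. Take a disjoint union of copies of $G(k,1/2)$ with $k\approx\sqrt{\log n}$. Some copy is likely to be complete, so $\|A-\bar A\|$ is of order $k$, while the degrees suggest $\sqrt k$. This example goes back to Seginer \cite{Seg}. One would like a complete list of obstacles.

Each edge contributes a matrix of rank two to $A$ and a matrix of rank one to the combinatorial Laplacian. Likewise, an entry or a row of a random matrix, or a sample point in a covariance matrix, contributes a matrix of rank one. So we ask a more general question.

\begin{question}\label{q}
How large, up to a constant factor, is the deviation of a sum of independent low-rank random matrices from its mean?
\end{question}

\subsection{General bounds lose a logarithm, sharp bounds need structure}

Rudelson's inequality \cite{Rud} and the matrix Bernstein inequality \cite{Oli,Tro} apply to such sums, but they lose powers of $\log n$. This is why they are ineffective for graphs of bounded degree. The inequalities of \cite{BBvH,BrvH}, based on free probability, are sharp when certain parameters of the summands are smaller than the standard deviation of the sum by a power of $\log n$. Bounded-degree graphs are again outside this range.

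More is known for independent entries. The norm was determined for identically distributed entries by Seginer \cite{Seg}. For Gaussian entries with arbitrary variances it was determined by Lata{\l}a, van Handel and Youssef \cite{LvHY}, building on \cite{BvH}. Upper bounds for inhomogeneous graphs are given in \cite{BvH,LvHY,BBK}. For weighted random signs, Lata{\l}a and \'Swi\k{a}tkowski \cite{LS} proved a lower bound and conjectured that it is sharp. Lata{\l}a \cite{Lat24} proved this up to a factor $\log\log\log n$, and without that factor for weights in $\{0,1\}$. We know of no earlier two-sided estimate for arbitrary distributions.

\subsection{Concentration can be tested on one vector}

We write $|x|$ for the Euclidean norm, and $\|B\|$ and $\|B\|_F$ for the operator and Frobenius norms. For a random number, vector or matrix $\xi$ we put $\|\xi\|_{L^p}=(\E\|\xi\|^p)^{1/p}$. The letters $C,c$ denote positive absolute constants, and $\asymp$ means equality up to such constants. Suprema over $x$ and $y$ run over deterministic unit vectors.

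\begin{assumption}\label{as:main}
$Z_1,\dots,Z_N$ are independent, integrable, real $n_1\times n_2$ random matrices of rank at most $r$. We set
\[
X_i=Z_i-\E Z_i,\qquad X=\sum_{i=1}^N X_i,\qquad n=\min(n_1,n_2).
\]
\end{assumption}

\begin{theorem}[Concentration of low-rank sums]\label{thm:main}
Under Assumption~\ref{as:main}, let $p\ge\max(2,\log n)$ and
\[
\mathcal R_p=\sup_y\|Xy\|_{L^p}+\sup_x\|X^\T x\|_{L^p}+\big\|\max_i\|X_i\|\big\|_{L^p}.
\]
Then
\[
c\,\mathcal R_p\le\|X\|_{L^p}\le Cr^4\,\mathcal R_p .
\]
\end{theorem}

Moments of order $\log n$ describe events of polynomially small probability. A net argument requires each fixed vector to behave well with probability $1-e^{-Cn}$. The theorem says that $1-n^{-C}$ is enough; see Theorem~\ref{thm:bounded} for a version in terms of probabilities. The power of $r$ has not been optimized.

\begin{remark}[Scalar sums]
Theorem~\ref{thm:scalar} expresses $\mathcal R_p$ through the largest summand and the moments of sums of independent real random variables. Such moments are known up to constants \cite{Lat97}. In this sense Question~\ref{q} is answered completely for $p\ge\log n$.
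\end{remark}

\begin{remark}[Weak variance]
Let $X=\sum g_iB_i$ be a Gaussian series with symmetric coefficients of rank at most $r$. Put $\sigma^2=\|\sum B_i^2\|$ and $\sigma_*^2=\sup_{x,y}\sum\ip{x}{B_iy}^2$. Splitting each $g_i$ into many independent pieces makes the last term of $\mathcal R_p$ negligible, and Gaussian concentration gives $\|Xy\|_{L^p}\le\sigma+C\sqrt p\,\sigma_*$. Hence
\[
\E\|X\|\le Cr^4\big(\sigma+\sigma_*\sqrt{\log n}\big).
\]
A bound of this form was once proposed for all Gaussian series (see \cite{Tro,Ban}), and was disproved in \cite{BBvH}. It does hold when the rank is bounded.
\end{remark}

\begin{remark}[The rank matters]
The same counterexample shows that the constant in Theorem~\ref{thm:main} must depend on $r$. Let $X$ be the sum of $k$ large independent normalized GOE matrices acting on the different factors of a tensor product. Then $\|X\|\approx 2k$, while $\mathcal R_{\log n}=O(\sqrt k)$.
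\end{remark}

\subsection{Matrices with independent entries}

For independent entries the theorem also determines the expected norm, in a form that does not involve the dimension. Let $\Log k=\max(1,\log k)$.

\begin{theorem}[Independent entries]\label{thm:entries}
Let $X$ be an $n\times n$ matrix with independent mean zero entries, and let
\[
M=\E\max_i|X_{i\cdot}|+\E\max_j|X_{\cdot j}|,
\]
where $X_{i\cdot}$ and $X_{\cdot j}$ are its rows and columns. Let $\e_{ij}$ be independent random signs, $\tilde X_{ij}=\e_{ij}X_{ij}\mathbf 1\{|X_{ij}|\le4M\}$, and
\[
\gamma=\max_{1\le k\le n}\ \min_{|I|\le k}\ \sup_{x,y}\Big\|\sum_{i,j\notin I}\tilde X_{ij}x_iy_j\Big\|_{L^{\Log k}} .
\]
Then $\E\|X\|\asymp M+\gamma$.
\end{theorem}

For weighted random signs the truncation has no effect, and this is the conjecture of \cite{LS}.

Section~\ref{s:outline} describes the proof, and Section~\ref{s:app} states the consequences for graphs and covariance matrices. Theorem~\ref{thm:main} is proved in Sections~\ref{s:scalar}--\ref{s:proof}, Theorem~\ref{thm:entries} in Section~\ref{s:entries}, and the corollaries in Section~\ref{s:cor}. We use without further comment the symmetrization, L\'evy, Bernstein and Bennett inequalities; see \cite{LT}.

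\section{Outline of the argument}\label{s:outline}

We may assume that $X$ is a symmetric matrix, and we bound $\E X^py$ for a fixed vector $y$. This is a sum of matrix products indexed by words of length $p$ in which every letter is repeated. For independent entries the words are walks on a graph, which one can count. In general there is no graph, and the products have signs. We proceed in three steps.

\subsection{Directions}

We group the initial segments of words according to the information needed to continue them, and record the direction of the sum over each group. This bounds $|\E X^py|$ by a sum of products of numbers $|\ip{x_t}{B_tx_{t-1}}|$, where $B_t$ is the $t$-th factor. The unit vector $x_t$ plays the role of the position of a walk. It can be computed from the first $t$ letters, and also from the last $p-t$ letters. To obtain both properties we use the color coding of Alon, Yuster and Zwick \cite{AYZ}.

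\subsection{Weights}

Next we split each $|\ip{x_t}{B_tx_{t-1}}|$ into a factor depending on $x_{t-1}$ and a factor depending on $x_t$. We want the squares of these factors to have a bounded sum over all choices of the letter, like transition probabilities. This requires weights, which serve a purpose similar to that of Grothendieck's factorization in \cite{LLV15}.

The weights depend on the word through a matrix $\theta$ with $2r+2$ columns and $\|\theta\|_F^2\le p$. We choose $\theta$ to maximize a potential resembling that of Tyler's estimator \cite{Tyl}. The inequality we need says that the Laplace operator is nonpositive at a maximum. Second-order conditions at low-rank maxima are used in a related way in \cite{MMMO}. Only in this step do we use the hypothesis on fixed vectors.

\subsection{Summation}

If $\theta$ were the same for all words, the Cauchy--Schwarz inequality would finish the proof. A union bound over $\theta$ would cost $e^{Cn}$. Instead we describe a random procedure that writes a word and learns $\theta$ as it goes. The perceptron argument \cite{Nov} shows that it needs only $O(p)$ corrections. Each can be guessed at bounded cost, so the total loss is exponential in $p$, which is a constant factor in the norm.

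\section{Concentration of graphs and covariance matrices}\label{s:app}

\subsection{Graphs with arbitrary edge probabilities}

Let $A$ be the adjacency matrix of a random graph without loops and with independent edges. Let $\mathcal Q_p$ be the set of all matrices of edge probabilities $Q$ whose relative entropy with respect to $\bar A$ is at most $p$:
\[
\sum_{i<j}\Big[Q_{ij}\log\frac{Q_{ij}}{\bar A_{ij}}+(1-Q_{ij})\log\frac{1-Q_{ij}}{1-\bar A_{ij}}\Big]\le p .
\]
Let $d(Q)$ denote the largest row sum of $Q$.

\begin{corollary}[Adjacency matrix]\label{cor:adj}
If all $\bar A_{ij}\le1/2$ and $p\ge\max(3,\log n)$, then
\[
1+\|A-\bar A\|_{L^p}\asymp1+\max_{Q\in\mathcal Q_p}\Big(\sqrt{d(Q)}+\|Q-\bar A\|\Big).
\]
\end{corollary}

The right side is deterministic, and it lists exactly two obstacles. The first is a vertex of high degree, familiar from \cite{FO,LLV15,LLV17}. The second is a change of the edge probabilities that has small entropy and large norm, as in Seginer's example.

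Now let $L(B)=\mathrm{diag}(B\mathbf 1)-B$ be the combinatorial Laplacian, and let $B_\tau=B+\tau\mathbf 1\mathbf 1^\T$, $\tau\ge0$, be the regularization studied in \cite{LLV15}. Suppose that the weighted graph $\bar A_\tau$ is connected. Let $\e(B)$ be the smallest $\e\ge 0$ with
\[
(1-\e)L(\bar A_\tau)\preceq L(B_\tau)\preceq(1+\e)L(\bar A_\tau).
\]
Let $R$ be the largest effective resistance in $\bar A_\tau$ between vertices $i,j$ with $\bar A_{ij}>0$. Note that $R\le2/(n\tau)$.

\begin{corollary}[Laplacian]\label{cor:lap}
If $R\le1$ and $p\ge\max(3,\log n)$, then
\[
\sqrt R+\|\e(A)\|_{L^p}\asymp\sqrt R+\max_{Q\in\mathcal Q_p}\e(Q).
\]
\end{corollary}

Smallness of $\e(A)$ is the notion of approximation used in spectral sparsification. It forces all degrees to concentrate, so it is a stronger property than concentration of the normalized Laplacian. In particular, Corollary~\ref{cor:lap} does not contain the bounds of \cite{LLV15,LLV17} on the latter.

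\subsection{Sample covariance matrices}

\begin{corollary}[Independent vectors]\label{cor:psd}
For any independent random vectors $Y_i$ in $\R^n$ and $p\ge\max(1,\log n)$,
\[
\Big\|\sum_iY_iY_i^\T\Big\|_{L^p}\asymp\sup_x\Big\|\sum_i\ip{Y_i}{x}^2\Big\|_{L^p}+\big\|\max_i|Y_i|^2\big\|_{L^p}.
\]
\end{corollary}

Removing the logarithm from Rudelson's inequality under moment assumptions has been the subject of much work, including \cite{ALPT,Ver,SV,Tik}. Our estimate reduces this problem to Bennett's inequality.

\begin{corollary}[Heavy tails]\label{cor:cov}
Let $2<q\le4$. Let $Y_1,\dots,Y_N$ be independent copies of a random vector $Y\in\R^n$ with $\E YY^\T=I$ and $\sup_x\|\ip Yx\|_{L^q}\le L$. Then
\[
\E\Big\|\frac1N\sum_{i=1}^NY_iY_i^\T-I\Big\|\le C_q\Big[\frac1N\E\max_i|Y_i|^2+L^2\Big(\frac nN\Big)^{1-2/q}\Big],
\]
where $C_q$ depends only on $q$.
\end{corollary}

Tikhomirov \cite{Tik} proved a high-probability bound of this form with an additional factor $\log^4(N/n)$ in the last term, and obtained the Bai--Yin rate $\sqrt{n/N}$ for $q>4$. Corollary~\ref{cor:cov} gives that rate at $q=4$.

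\section{Scalar sums and normalization}\label{s:scalar}

The following is a standard consequence of the argument of Hoffmann-J{\o}rgensen.

\begin{lemma}[From one tail bound to all moments]\label{lem:scalar}
Let $p\ge1$, and let $S$ be a finite sum of independent random variables bounded by $1$ in absolute value, all symmetric or all nonnegative. If $\P\{|S|>1\}\le e^{-p}$, then
\[
\|S\|_{L^q}\le2+8q/p\quad(q\ge1),\qquad\E e^{p|S|/32}\le e^{p/2}.
\]
\end{lemma}

\begin{proof}
Let $S_k$ be the partial sums. For each $j$ we have $\P\{\max_{k>j}|S_k-S_j|>1\}\le2e^{-p}\le e^{-p/4}$. This is clear for nonnegative summands. For symmetric ones it is L\'evy's inequality, with the summands after the $j$-th listed first. Stop the walk each time it has moved by more than $1$ since the previous stop. Each stage moves it by at most $2$, so $|S|>2l$ requires $l$ stops and has probability at most $e^{-pl/4}$. Therefore $\P\{|S|>2+t\}\le e^{-pt/8}$ for $t\ge0$. Both claims follow by integration.
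\end{proof}

We also note that independent nonnegative variables $\eta_i$ satisfy
\begin{equation}\label{eq:max}
\P\{\text{all }\eta_i=0\}\sum_i\E\eta_i\le\E\max_i\eta_i ,
\end{equation}
because $\max_i\eta_i\ge\sum_i\eta_i\mathbf 1\{\eta_j=0\text{ for all }j\ne i\}$.

Until the end of Section~\ref{s:moment} we work in the following setting.

\begin{assumption}[Normalized model]\label{as:norm}
The number $p\ge2$ is an even integer. The $Z_i$ are independent matrices of the form $\left(\begin{smallmatrix}0&B\\B^\T&0\end{smallmatrix}\right)$ on $\R^{n_1}\oplus\R^{n_2}$, of norm at most $1$ and rank at most $r\le n_1+n_2$. Each takes finitely many values and has the same law as its negative. With $X=\sum Z_i$, for all $|x|,|y|\le1$,
\begin{equation}\label{eq:norm}
\E\exp\big(32p\ip x{Xy}\big)\le e^p,\qquad\E\exp\Big(32p\sum_i|Z_iy|^2\Big)\le e^p.
\end{equation}
\end{assumption}

A \emph{direction} is a unit vector lying in $\R^{n_1}$ or in $\R^{n_2}$. A direction $x$ satisfies $\ip x{Z_ix}=0$.

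\section{Words and their directions}\label{s:words}

A \emph{letter} $a$ consists of an index $i(a)$ and a value $B_a$ that $Z_{i(a)}$ takes with probability $\pi_a>0$. A \emph{word} is a sequence $w=(a_1,\dots,a_p)$ of letters in which different letters have different indices, and each letter that occurs does so at least twice. We write $a\in w$ for the distinct letters of $w$ and $k_a$ for their multiplicities, and put $\pi(w)=\prod_{a\in w}\pi_a$.

In the expansion of $\E X^p$, the terms in which some index occurs exactly once vanish. Hence
\begin{equation}\label{eq:expand}
\E X^py=\sum_w\pi(w)\,B_{a_p}\cdots B_{a_1}y .
\end{equation}

\begin{proposition}[Directions]\label{prop:dir}
For every direction $y$ there are a set $\mathcal W$ of words, and directions $x_t=x_t(w)$ for $w\in\mathcal W$ and $0\le t\le p$, with the following properties.
\begin{enumerate}[(i)]
\item On $\mathcal W$, the vector $x_t$ is a function of $(a_1,\dots,a_t)$. It is also a function of $(a_{t+1},\dots,a_p)$.
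\item We have
\[
|\E X^py|\le(3e)^p\sum_{w\in\mathcal W}\pi(w)\prod_{t=1}^p|\ip{x_t}{B_{a_t}x_{t-1}}| .
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Each position in a word is the first, the last, or a middle occurrence of its letter. This divides the words according to at most $3^p$ \emph{patterns}. All words of a given pattern have the same number $j$ of distinct letters. Color the indices $1,\dots,N$ independently and uniformly with $j$ colors, and give each letter the color of its index. A word is \emph{rainbow} if its letters receive all $j$ colors. This has probability $j!/j^j\ge e^{-p}$, the same for each word of the pattern.

By averaging \eqref{eq:expand} we can therefore fix a pattern and a coloring such that the set $\mathcal W$ of rainbow words of that pattern satisfies
\begin{equation}\label{eq:rainbow}
|\E X^py|\le(3e)^p\Big|\sum_{w\in\mathcal W}\pi(w)B_{a_p}\cdots B_{a_1}y\Big| .
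\end{equation}

Cut $w\in\mathcal W$ into the prefix $(a_1,\dots,a_t)$ and the remaining suffix. Its \emph{state} at time $t$ consists of the set $O$ of letters that occur in both parts, and the set $F$ of colors that occur in the prefix.

Since the pattern is fixed, the prefix determines the state: $O$ consists of its letters whose last occurrence has not been reached. The suffix determines the state too. Indeed, $O$ consists of the letters of the suffix whose first occurrence is not in the suffix, and the colors of its other letters form the complement of $F$.

If two words in $\mathcal W$ have the same state at time $t$, then the prefix of one followed by the suffix of the other is again in $\mathcal W$. To see this, note that the letters of the prefix outside $O$ have colors in $F$, while those of the suffix outside $O$ have colors not in $F$.

For a state $s$ at time $t$, let $\phi_t(s)$ be the sum of $\pi(a_1,\dots,a_t)B_{a_t}\cdots B_{a_1}y$ over all distinct prefixes with state $s$. Here $\pi$ is again a product over distinct letters. By the previous paragraph, the letters that may follow a prefix, and the states they lead to, depend only on its state. Thus
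\begin{equation}\label{eq:rec}
\phi_t(s)=\sum_{(s',a)\to s}\pi_{a,t}\,B_a\,\phi_{t-1}(s'),
\end{equation}
where $\pi_{a,t}=\pi_a$ if position $t$ is a first occurrence, and $\pi_{a,t}=1$ otherwise.

The vector $\phi_t(s)$ lies in $\R^{n_1}$ or in $\R^{n_2}$, so we can write $\phi_t(s)=|\phi_t(s)|\,x_t(s)$ with a direction $x_t(s)$. Taking the inner product of \eqref{eq:rec} with $x_t(s)$ gives
\[
|\phi_t(s)|=\sum_{(s',a)\to s}\pi_{a,t}\,\ip{x_t(s)}{B_ax_{t-1}(s')}\,|\phi_{t-1}(s')| .
\]
Let $x_t(w)$ be the direction attached to the state of $w$ at time $t$. Then (i) holds. There is just one state at time $p$, and its vector $\phi_p$ is the sum in \eqref{eq:rainbow}. Iterating the last identity gives (ii).
\end{proof}

\section{Construction of the weights}\label{s:weights}

\subsection{A family of factorizations}

Put
\[
m=2r+2\le4r,\qquad K=16r^4 .
\]
For each letter write $B_a=U_a\Lambda_aU_a^\T$, where $U_a$ has $r$ orthonormal columns and $\Lambda_a$ is a symmetric $r\times r$ matrix with $\|\Lambda_a\|\le1$. Given an $(n_1+n_2)\times m$ matrix $\theta$, let $\alpha_a=U_a^\T\theta$ and $W_a=I+\alpha_a\alpha_a^\T$, and define
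\begin{align*}
\rho_a(x)&=|W_a^{-1/2}U_a^\T x|^2,\\
\kappa_a(x)&=|W_a^{1/2}\Lambda_aU_a^\T x|^2=|B_ax|^2+|\theta^\T B_ax|^2,\\
h_a&=\|B_a\theta\|_F^2+\sqrt{1+\|\theta^\T B_a\theta\|_F^2}-1,\\
D_i&=\sum_{a:\,i(a)=i}\pi_ae^{h_a}.
\end{align*}
Note that $h_a\ge0$ and $D_i\ge1$. We will use $\kappa_a$ when the letter $a$ is met for the first time, and $\rho_a$ when it is met again.

\begin{lemma}[Factorization]\label{lem:factor}
For all $\theta$, $a$, $x$ and $y$,
\[
\ip x{B_ay}^2\le\kappa_a(x)\rho_a(y)\le(2+h_a)^2\rho_a(x)\rho_a(y).
\]
\end{lemma}

\begin{proof}
We drop the subscript. The first inequality is Cauchy--Schwarz. For the second, we have $\kappa(x)\le\|W^{1/2}\Lambda W^{1/2}\|^2\rho(x)$. Since $W=[I,\alpha][I,\alpha]^\T$,
\[
\|W^{1/2}\Lambda W^{1/2}\|=\left\|\begin{pmatrix}\Lambda&\Lambda\alpha\\\alpha^\T\Lambda&\alpha^\T\Lambda\alpha\end{pmatrix}\right\|\le\max(1,\|\theta^\T B\theta\|)+\|B\theta\|\le2+h .\qedhere
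\]
\end{proof}

\begin{lemma}[Stability]\label{lem:stable}
Let hats denote the same quantities computed from another matrix $\hat\theta$, and let $\delta_a=\|U_a^\T(\theta-\hat\theta)\|_F$. Then
\[
\hat\rho_a\le(1+\delta_a)^2\rho_a,\qquad\hat\kappa_a\le(1+\delta_a)^2\kappa_a,\qquad\hat h_a\le3h_a+4\delta_a^2 .
\]
The same holds with $\theta$ and $\hat\theta$ interchanged.
\end{lemma}

\begin{proof}
From $|\hat\alpha^\T z|\le|\alpha^\T z|+\delta|z|$ we get $\hat W\preceq(1+\delta)^2W$. By symmetry $W\preceq(1+\delta)^2\hat W$. This proves the first two claims. The third follows from
\begin{gather*}
\|\Lambda\hat\alpha\|_F^2\le2\|\Lambda\alpha\|_F^2+2\delta^2,\\
\|\hat\alpha^\T\Lambda\hat\alpha-\alpha^\T\Lambda\alpha\|_F\le2\delta\|\Lambda\alpha\|_F+\delta^2\le\|\Lambda\alpha\|_F^2+2\delta^2 .\qedhere
\end{gather*}
\end{proof}

\begin{lemma}[Normalizing constants]\label{lem:D}
If $\|\theta\|_F^2\le p/r^2$, then $\prod_iD_i\le e^p$.
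\end{lemma}

\begin{proof}
Let $\theta_1,\dots,\theta_m$ be the columns of $\theta$. The function $u\mapsto\sqrt{1+u}-1$ is subadditive on $[0,\infty)$. Also $\sqrt{1+u^2}-1\le\log\cosh u$, as one sees by comparing derivatives. Hence
\[
\prod_iD_i\le\E\exp\Big(\sum_j\sum_i|Z_i\theta_j|^2+\sum_{j,l}\sum_i\log\cosh\ip{\theta_j}{Z_i\theta_l}\Big).
\]
Apply H\"older's inequality to the $s=m+m^2\le32r^2$ terms indexed by $j$ and by $(j,l)$. Since $\cosh^su\le\cosh su$ and the $Z_i$ are independent and symmetrically distributed,
\[
\E\prod_i\cosh^s\ip{\theta_j}{Z_i\theta_l}\le\E\exp\big(s\ip{\theta_j}{X\theta_l}\big).
\]
As $s|\theta_j||\theta_l|\le32p$ for all $j,l$, each of the $s$ expectations is at most $e^p$ by \eqref{eq:norm}.
\end{proof}

\subsection{Choosing the factorization for a given word}

\begin{theorem}[Weights]\label{thm:weights}
For every word $w$ there is a matrix $\theta=\theta(w)$, depending only on the letters of $w$ and their multiplicities, such that
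\[
\|\theta\|_F^2\le\frac p{4r^3},\qquad\prod_iD_i\le e^p,
\]
and for every direction $x$,
\begin{equation}\label{eq:weights}
\sum_{a\in w}k_a\rho_a(x)+\sum_{\textup{all }a}\frac{\pi_ae^{h_a}}{D_{i(a)}}\cdot\frac{\kappa_a(x)}{1+h_a}\le2K .
\end{equation}
\end{theorem}

\begin{proof}
Let $\theta$ maximize the smooth function
\[
\Psi(\theta)=\sum_{a\in w}k_a\log\det W_a+\sum_i\log D_i-K\|\theta\|_F^2
\]
on the ball $\|\theta\|_F^2\le p/r^2$. We have $W_a(\theta)\preceq4W_a(\theta/2)$ and $\sum k_a=p$. So Lemma~\ref{lem:D} gives
\[
0\le\Psi(\theta)-\Psi(\theta/2)\le pr\log4+p-\tfrac34K\|\theta\|_F^2 .
\]
It follows that $\|\theta\|_F^2\le p/(4r^3)$. In particular, $\theta$ is an interior point of the ball.

Fix a direction $x$. For a function $f$ of $\theta$, let $\Delta f$ denote the Laplace operator of $\xi\mapsto f(\theta+x\xi^\T)$, $\xi\in\R^m$, evaluated at $\xi=0$. Then $\Delta\Psi\le0$ and $\Delta\|\theta\|_F^2=2m$. We bound the remaining terms from below, dropping the subscript $a$.

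Put $z=U^\T x$ and let $\alpha^1,\dots,\alpha^m$ be the columns of $\alpha$. The first and second derivatives of $W$ in $\xi_j$ are $z(\alpha^j)^\T+\alpha^jz^\T$ and $2zz^\T$. Therefore
\[
\Delta\log\det W=2m\rho(x)-2z^\T W^{-1}\alpha\alpha^\T W^{-1}z-2\rho(x)\tr(W^{-1}\alpha\alpha^\T).
\]
Since $\alpha\alpha^\T\preceq W$, we obtain
\begin{equation}\label{eq:lap1}
\Delta\log\det W\ge2(m-1-r)\rho(x)=m\rho(x).
\end{equation}

Next, $\Delta\|B\theta\|_F^2=2m|Bx|^2$. Put $G=\theta^\T B\theta$, $\nu=(1+\|G\|_F^2)^{1/2}$ and $b=\theta^\T Bx$. Because $\ip x{Bx}=0$, the perturbation changes $G$ into $G+b\xi^\T+\xi b^\T$, which is affine in $\xi$. Hence
\[
\Delta\nu=\frac{(2m+2)|b|^2}{\nu}-\frac{4|Gb|^2}{\nu^3}\ge\frac{(2m-2)|b|^2}{\nu}.
\]
As $1\le\nu\le1+h$, this shows that $\Delta h\ge m\kappa(x)/(1+h)$.

Finally, $\Delta\log D_i$ is the average of $\Delta h_a$ under the probabilities $\pi_ae^{h_a}/D_i$, plus a sum of variances. Thus
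\begin{equation}\label{eq:lap2}
\Delta\log D_i\ge m\sum_{a:\,i(a)=i}\frac{\pi_ae^{h_a}}{D_i}\cdot\frac{\kappa_a(x)}{1+h_a}.
\end{equation}
Substituting \eqref{eq:lap1} and \eqref{eq:lap2} into $\Delta\Psi\le0$ proves \eqref{eq:weights}.
\end{proof}

\section{Summation over words}\label{s:sum}

A \emph{rule} assigns a direction to each sequence of fewer than $p$ letters. Fix a rule. For a word $w=(a_1,\dots,a_p)$, let $x_{t-1}$ be the direction assigned to $(a_1,\dots,a_{t-1})$. Computing all quantities from $\theta(w)$, define $\ell(w)=\ell_1\cdots\ell_p$, where, with $a=a_t$,
\begin{equation}\label{eq:ell}
\ell_t=\begin{cases}\pi_ae^{h_a/18}\kappa_a(x_{t-1})/D_{i(a)}&\text{if $t$ is the first occurrence of $a$},\\ k_a\rho_a(x_{t-1})&\text{otherwise}.\end{cases}
\end{equation}

\begin{theorem}[Summation]\label{thm:sum}
For every rule, $\sum_w\ell(w)\le(CK)^p$.
\end{theorem}

\begin{proof}
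We construct a single random procedure that outputs each word $w$ with probability at least $(CK)^{-p}\ell(w)$. This suffices, since probabilities sum to at most one.

\smallskip\noindent\emph{The procedure.}
It begins by choosing uniformly one of the $2^{p-1}$ compositions $p=\hat k_1+\hat k_2+\cdots$ into positive integers. It maintains a sequence of letters, initially empty; a matrix $\hat\theta$, initially zero; and numbers $\hat D_1,\dots,\hat D_N$, initially equal to $1$. The quantities $\hat\rho_a,\hat\kappa_a,\hat h_a$ are computed from $\hat\theta$, but the $\hat D_i$ are separate variables.

Let $x$ be the direction that the rule assigns to the current sequence. If $a$ is the $j$-th distinct letter of that sequence, its \emph{mass} is $\hat k_j\hat\rho_a(x)$. Every other letter $a$ has mass $\pi_ae^{\hat h_a/6}\hat\kappa_a(x)/\hat D_{i(a)}$.

At each step the procedure performs one of four operations, chosen uniformly at random. In the last three, $a$ is the letter drawn most recently.
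\begin{itemize}
\item \emph{Draw} a letter with probability proportional to its mass.
\item \emph{Append} $a$ to the sequence.
\item \emph{Shift:} add $\pm u/(2r)$ to a column of $\hat\theta$, where $u$ is a column of $U_a$. The choice is uniform among the $2rm\le8r^2$ possibilities.
\item \emph{Double} $\hat D_{i(a)}$.
\end{itemize}
The procedure outputs the sequence when its length reaches $p$. It stops without output if an operation is undefined.

\smallskip\noindent\emph{Repairs.}
Fix a word $w$ with $\ell(w)>0$, and let $\theta=\theta(w)$. Suppose that the composition chosen at the start lists the multiplicities of $w$ in order of first appearance, and that the current sequence is a prefix of $w$. Call a letter $a$ \emph{accurate} if
\[
\delta_a=\|U_a^\T(\theta-\hat\theta)\|_F\le1\qquad\text{and}\qquad\hat D_{i(a)}\ge D_{i(a)}/2 .
\]

An inaccurate letter allows a \emph{repair}. If $\delta_a>1$, then one of the $rm\le4r^2$ entries of $U_a^\T(\theta-\hat\theta)$ exceeds $1/(2r)$ in absolute value. The corresponding shift decreases $\|\theta-\hat\theta\|_F^2$ by at least $1/(4r^2)$, and it decreases $\delta_a^2$ by exactly the same amount. If $\delta_a\le 1$, the repair is to double $\hat D_{i(a)}$. This preserves the inequalities $\hat D_i\le D_i$.

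By Theorem~\ref{thm:weights}, any succession of repairs contains at most $4r^2\|\theta\|_F^2\le p/r$ shifts and at most $\sum_i\log_2D_i\le2p$ doublings.

For an accurate letter, Lemma~\ref{lem:stable} gives $\hat\rho_a\le4\rho_a$, $\hat\kappa_a\le4\kappa_a$ and
\[
e^{\hat h_a/6}\le2e^{h_a/2}\le\frac{4e^{h_a}}{1+h_a}.
\]
So its mass is at most $32$ times the corresponding term of \eqref{eq:weights}. Consequently,
\begin{equation}\label{eq:acc}
\text{the accurate letters have total mass at most }64K .
\end{equation}

In the other direction, let $a=a_t$ be the next letter of $w$, accurate or not. By Lemma~\ref{lem:stable} and $\hat D_i\le D_i$, its mass is at least
\begin{equation}\label{eq:next}
(1+\delta_a)^{-2}e^{-2\delta_a^2/9}\,\ell_t\ge\tfrac12e^{-2\delta_a^2}\,\ell_t .
\end{equation}

\smallskip\noindent\emph{Guided runs.}
We now define a second probability distribution on runs, under which the output is always $w$. Choose the correct composition, and do the following for $t=1,\dots,p$.
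\begin{enumerate}[(a)]
\item While the total mass exceeds $128K$, draw a letter conditioned to be inaccurate, and make one repair with it.
\item Draw $a_t$ and append it.
\item If $t<p$, make repairs with $a_t$ until $\delta_{a_t}\le1$.
\end{enumerate}
When several repairs are possible, take the first in a fixed order. There are at most $3p$ repairs in all, so a guided run ends after at most $8p$ operations.

Let $\delta(t)$ be the value of $\delta_{a_t}$ during step (b). The error $\|\theta-\hat\theta\|_F^2$ never increases. Step (c) decreases it by at least $\delta(t)^2-1$, and at the end it is at least $\delta(p)^2$. Hence
\begin{equation}\label{eq:delta}
\sum_{t=1}^p\delta(t)^2\le p+\|\theta\|_F^2\le2p .
\end{equation}

Consider the ratio of the probability of a guided run under the original procedure to its probability under the guided distribution. The composition contributes at least $2^{-p}$ to this ratio. The choices of operations contribute at least $4^{-8p}$, and the choices of shifts at least $(8r^2)^{-p/r}\ge8^{-p}$. By \eqref{eq:acc}, the event on which we condition in (a) has probability at least $1/2$, so these draws contribute at least $2^{-3p}$. By \eqref{eq:next} and \eqref{eq:delta}, the draws in (b) contribute at least $(256K)^{-p}e^{-4p}\ell(w)$.

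Thus the ratio is at least $(CK)^{-p}\ell(w)$ for every guided run. Summing over the guided runs completes the proof.
\end{proof}

\section{The moment bound, and proof of Theorem~\ref{thm:main}}\label{s:proof}

\subsection{The normalized model}\label{s:moment}

\begin{proposition}[Moment bound]\label{prop:moment}
Under Assumption~\ref{as:norm}, every direction $y$ satisfies $|\E X^py|\le(Cr^4)^p$.
\end{proposition}

\begin{proof}
Take $\mathcal W$ and $x_t(w)$ from Proposition~\ref{prop:dir}. By property (i), there is a rule assigning $x_t(w)$ to $(a_1,\dots,a_t)$, and a second rule assigning $x_t(w)$ to $(a_p,\dots,a_{t+1})$, for all $w\in\mathcal W$. Let $\ell$ and $\ell'$ be the weights \eqref{eq:ell} of these two rules. Let $w'$ be the reversal of $w$, and note that $\theta(w')=\theta(w)$.

Fix $w\in\mathcal W$. Let $\Pi$ be the product over $t$ of the following factors, where $a=a_t$:
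\[
\kappa_a(x_{t-1})\rho_a(x_t),\qquad\rho_a(x_{t-1})\rho_a(x_t),\qquad\rho_a(x_{t-1})\kappa_a(x_t),
\]
according as $t$ is the first, a middle, or the last occurrence of $a$. By Lemma~\ref{lem:factor},
\[
\prod_{t=1}^p|\ip{x_t}{B_{a_t}x_{t-1}}|\le\sqrt\Pi\,\prod_{a\in w}(2+h_a)^{k_a-2}.
\]
By \eqref{eq:ell},
\[
\sqrt{\ell(w)\ell'(w')}=\sqrt\Pi\,\prod_{a\in w}\frac{\pi_ae^{h_a/18}k_a^{k_a-1}}{D_{i(a)}}.
\]
For $k\ge2$ we have
\[
(2+h)^{k-2}\le18^{k-2}(k-2)!\,e^{(2+h)/18}\le18^kk^{k-1}e^{h/18}.
\]
The letters of $w$ have different indices, so $\prod_{a\in w}D_{i(a)}\le e^p$. Therefore
\[
\pi(w)\prod_{t=1}^p|\ip{x_t}{B_{a_t}x_{t-1}}|\le(18e)^p\sqrt{\ell(w)\ell'(w')}.
\]
Sum over $w$, and apply the Cauchy--Schwarz inequality and Theorem~\ref{thm:sum}.
\end{proof}

\subsection{Bounded summands}

We return to rectangular matrices.

\begin{theorem}[From each vector to all vectors]\label{thm:bounded}
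In addition to Assumption~\ref{as:main}, suppose that the $Z_i$ are symmetrically distributed and $\|Z_i\|\le1$. Let $p\ge1$, and suppose that for all unit $x,y$, each of the events
\[
|\ip x{Xy}|>1,\qquad\sum_i|Z_iy|^2>1,\qquad\sum_i|Z_i^\T x|^2>1
\]
has probability at most $e^{-p}$. Then $\|X\|_{L^p}\le Cr^4n^{1/p}$. In particular,
\[
\P\{\|X\|>eCr^4\}\le ne^{-p}.
\]
\end{theorem}

\begin{proof}
We may assume $r\le n=n_2$. Choose an even integer $p'\in[p,2p]$, and let
\[
\tilde Z_i=2^{-11}\begin{pmatrix}0&Z_i\\Z_i^\T&0\end{pmatrix},\qquad\tilde X=\sum_i\tilde Z_i .
\]
These summands have rank at most $2r$. For $|x|,|y|\le1$ in $\R^{n_1}\oplus\R^{n_2}$, both $2^{11}|\ip x{\tilde Xy}|$ and $2^{22}\sum|\tilde Z_iy|^2$ are bounded by convex combinations of the variables in the hypothesis. Since $32p'\cdot2^{-11}\le p/32$, Lemma~\ref{lem:scalar} gives \eqref{eq:norm} for $p'$, with the smaller right side $e^{p/2}$.

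We can approximate the $Z_i$ uniformly by symmetrically distributed matrices that take finitely many values and obey the same bounds on rank and norm. The slack above ensures that \eqref{eq:norm} persists. So Proposition~\ref{prop:moment} applies to the approximations, and its conclusion passes to the limit. Summing over an orthonormal basis $(y_j)$ of $\R^{n_2}$, we get
\[
2^{-11p'}\E\|X\|^{p'}\le\sum_j\ip{y_j}{\E\tilde X^{p'}y_j}\le n(Cr^4)^{p'} .\qedhere
\]
\end{proof}

\subsection{Arbitrary summands: final result}

Define
\begin{gather*}
\omega_p=\sup_{x,y}\|\ip x{Xy}\|_{L^p},\qquad\mu_p=\big\|\max_i\|X_i\|\big\|_{L^p},\\
\sigma_p=\sup_y\Big\|\Big(\sum_i|X_iy|^2\Big)^{1/2}\Big\|_{L^p}+\sup_x\Big\|\Big(\sum_i|X_i^\T x|^2\Big)^{1/2}\Big\|_{L^p}.
\end{gather*}
The following statement contains Theorem~\ref{thm:main}.

\begin{theorem}[Concentration in terms of scalar sums]\label{thm:scalar}
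Under Assumption~\ref{as:main}, for $p\ge\max(2,\log n)$,
\[
\omega_p+\sigma_p+\mu_p\le3\mathcal R_p\le12\|X\|_{L^p}\le Cr^4(\omega_p+\sigma_p+\mu_p).
\]
\end{theorem}

\begin{proof}
Let $\e_i$ be independent random signs. We have $\sum|X_iy|^2=\E_\e|\sum\e_iX_iy|^2$ and $\max\|X_i\|\le\E_\e\|\sum\e_iX_i\|$. The first two inequalities follow from these by Jensen's inequality and symmetrization.

For the third, let $V_i=Z_i-Z_i'$, where the $Z_i'$ are independent copies. The $V_i$ are symmetrically distributed and have rank at most $2r$, and $\|X\|_{L^p}\le\|\sum V_i\|_{L^p}$. Their three parameters are at most $2\omega_p$, $2\sigma_p$ and $2\mu_p$. Put $T=2e(\omega_p+\sigma_p+\mu_p)$, which we may assume finite and positive.

By symmetry, replacing $V_i$ by $V_i\mathbf 1\{\|V_i\|\le T\}$ does not increase the parameters. By Markov's inequality, the truncated summands divided by $T$ satisfy the hypotheses of Theorem~\ref{thm:bounded}. So their sum has $L^p$ norm at most $Cr^4T$.

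It remains to bound $\sum\eta_i$, where $\eta_i=\|V_i\|\mathbf 1\{\|V_i\|>T\}$. Let $J$ be the number of nonzero $\eta_i$. Since $\P\{J>0\}\le e^{-p}$, independence gives $\E J\le2e^{-p}$. Hence
\[
\E(1+J)^p\le\E2^{pJ}\le\exp(2^p\E J)\le e^2 .
\]
By H\"older's inequality, independence and \eqref{eq:max},
\[
\E\Big(\sum_i\eta_i\Big)^p\le\sum_i\E\eta_i^pJ^{p-1}\le\E(1+J)^p\sum_i\E\eta_i^p\le2e^2(2\mu_p)^p .\qedhere
\]
\end{proof}

\section{Proof of Theorem~\ref{thm:entries} (independent entries)}\label{s:entries}

We pass from Theorem~\ref{thm:bounded} to a dimension-free bound by the block decomposition of \cite{LvHY}, which was adapted to random signs in \cite{LS}.

By symmetrization and scaling, assume that the entries are symmetric and $M=1/4$. Then $\P\{\max_i|X_{i\cdot}|>1\}\le1/4$. By \eqref{eq:max}, the entries exceeding $1$ in absolute value contribute at most $1$ to $\E\|X\|$. Deleting them does not increase $\E\|X\|$, by symmetry. Since $\E\|X\|\ge M/2$, it is enough to prove that $1+\E\|\tilde X\|\asymp1+\gamma$. From now on we write $X$ for $\tilde X$.

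The rows are independent, so
\begin{equation}\label{eq:rows}
\sum_i\P\{|X_{i\cdot}|>1\}\le\log(4/3)\le1/e .
\end{equation}
Lemma~\ref{lem:scalar} gives $\E|X_{i\cdot}|^2\le10$ for all $i$. For $k\ge3$, call a row \emph{$k$-exceptional} if its term in \eqref{eq:rows} exceeds $1/k$. There are at most $k$ such rows. For any other row, the $L^{\log k}$ norm of $|X_{i\cdot}|^2$ is at most $10$. The same statements hold for columns.

\subsection{The upper bound}

Let $I_k$ attain the minimum in the definition of $\gamma$, and let $I_k=[n]$ for $k\ge n$. Put $k_l=2^{8^l}$ and $J_0=\emptyset$. Obtain $J_{l+1}$ from $J_l$ by adding
\begin{itemize}
\item the set $I_{k_{l+1}}$;
\item the indices of the $k_{l+1}$-exceptional rows and columns;
\item all $j$ with $\max(\E X_{ij}^2,\E X_{ji}^2)>k_l^{-5}$ for some $i\in J_l$.
\end{itemize}
By induction $|J_l|\le k_l^2$, because $k_l^2+3k_{l+1}+20k_l^7\le k_{l+1}^2$. We say that the indices in $J_l\setminus J_{l-1}$ have \emph{level} $l$. Every index has a level.

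Let $X^{(l)}$ be the principal submatrix on levels $l$ and $l+1$. The matrix $X^{(1)}$ has bounded size and bounded entries. For $l\ge2$, put $p=\log k_{l-1}$. The size of $X^{(l)}$ is at most $e^{128p}$, and its indices lie outside $J_{l-1}$.

View $X^{(l)}$ as a sum of rank-one matrices, one for each entry. Its bilinear forms have $L^p$ norm at most $\gamma$. The two sums of squares in Theorem~\ref{thm:bounded} are convex combinations of squared column or row norms, so they have $L^p$ norm at most $10$. After rescaling, that theorem gives $\|X^{(l)}\|_{L^p}\le C(1+\gamma)$. Hence
\[
\P\{\|X^{(l)}\|>Cs(1+\gamma)\}\le s^{-\log k_{l-1}},\qquad s\ge1 .
\]
Summing over $l$ and integrating over $s\ge2$ yields $\E\max_l\|X^{(l)}\|\le C(1+\gamma)$. The entries whose row and column levels differ by at most one form a matrix of norm at most $3\max_l\|X^{(l)}\|$.

Now let $Y$ consist of the entries whose column level exceeds their row level by at least two. Consider two distinct rows of $Y$, the higher of whose levels is $l$. The entries of that row have variance at most $k_l^{-5}$. So the expected square of the inner product of the two rows is at most $10k_l^{-5}$. It follows that the off-diagonal part of $YY^\T$ has expected squared Frobenius norm at most
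\[
\sum_{l\ge1}10|J_l|^2k_l^{-5}\le1 .
\]
The diagonal part has norm at most $\max_i|X_{i\cdot}|^2$. Thus $\E\|Y\|\le M+1$. The remaining entries are treated in the same way after transposition.

\subsection{The lower bound}

Put $T=1+2\E\|X\|$. We show that each term of the maximum defining $\gamma$ is at most $CT$. For $k<36$ this follows from Bernstein's inequality.

For $k\ge36$, let $q=\lfloor\sqrt k/2\rfloor\ge3$. Call a pair of vectors $x,y$ of norm at most $1$ \emph{bad} if each has at most $q$ nonzero coordinates and $\P\{|\ip x{Xy}|>T\}>1/q$. The support of the pair is the union of the two supports. Take a maximal family of bad pairs with disjoint supports. It has fewer than $q$ members. Otherwise independence would give $\P\{\|X\|\le T\}\le(1-1/q)^q<1/2$, contradicting Markov's inequality. So the union $I$ of the supports has $|I|\le2q^2\le k$.

Let $x,y$ be unit vectors vanishing on $I$. Let $x',y'$ retain their $q$ largest coordinates in absolute value. The pair $x',y'$ is not bad, so Lemma~\ref{lem:scalar} gives $\|\ip{x'}{Xy'}\|_{L^{\log k}}\le CT$.

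The coordinates of $x-x'$ and $y-y'$ are at most $q^{-1/2}$ in absolute value. Therefore each of $\ip{x-x'}{Xy}$ and $\ip{x'}{X(y-y')}$ has variance at most $10/q$ and summands bounded by $q^{-1/2}$. By Bernstein's inequality, their $L^{\log k}$ norms are at most $C\log k/\sqrt q$, which is bounded. This completes the proof. \qed

\section{Proofs of the corollaries}\label{s:cor}

\subsection{Graphs}

\begin{lemma}[Moments and entropy]\label{lem:entropy}
Let $p\ge3$ and $S(B)=\sum_{i<j}c_{ij}(B_{ij}-\bar A_{ij})$, where $|c_{ij}|\le b$. Then
\[
b+\|S(A)\|_{L^p}\asymp b+\max_{Q\in\mathcal Q_p}|S(Q)| .
\]
\end{lemma}

\begin{proof}
Let $s$ denote the maximum, and let $A'$ be an independent copy of $A$.

Suppose that $\P\{S(A)>s\}\ge e^{-p}$. The law of $A$ conditioned on this event has relative entropy at most $p$. Relative entropy with respect to a product measure is at least the sum of the relative entropies of the marginals. So the conditional mean $Q$ of $A$ belongs to $\mathcal Q_p$. But $S(Q)>s$, a contradiction. The same applies to $-S$, so
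\[
\P\{|S(A)-S(A')|>2s\}\le4e^{-p}\le e^{-p/2}.
\]
Lemma~\ref{lem:scalar} and Jensen's inequality give $\|S(A)\|_{L^p}\le C(b+s)$.

Conversely, let $T=b+2e\|S(A)\|_{L^p}$. Then $\P\{|S(A)-S(A')|>T\}\le e^{-p}$. Lemma~\ref{lem:scalar} and Jensen's inequality give $\E\exp(p|S(A)|/32T)\le e^p$. Apply the Gibbs variational inequality to the product measure with mean $Q\in\mathcal Q_p$. It yields $p|S(Q)|/32T\le2p$, so $s\le64T$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:adj}]
Apply Theorem~\ref{thm:scalar} to $X=A-\bar A$, with one summand of rank at most two for each pair of vertices. Here $\mu_p\le1$, and Lemma~\ref{lem:entropy} gives $1+\omega_p\asymp1+\max_Q\|Q-\bar A\|$.

The sum of squares in $\sigma_p$ equals $\sum_iy_i^2|X_{i\cdot}|^2$, so $\sigma_p=2\max_i\|X_{i\cdot}\|_{L^p}$. If $d_i$ is the degree of vertex $i$, then $d_i/4\le|X_{i\cdot}|^2\le d_i+\E d_i$. By Lemmas~\ref{lem:scalar} and~\ref{lem:entropy},
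\[
1+\|d_i\|_{L^{p/2}}\asymp1+\|d_i\|_{L^p}\asymp1+\max_{Q\in\mathcal Q_p}\sum_jQ_{ij}.
\]
Hence $1+\sigma_p\asymp1+\max_Q\sqrt{d(Q)}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:lap}]
We work on the subspace $\mathbf 1^\perp$. For $i<j$ with $\bar A_{ij}>0$, let $v_{ij}=L(\bar A_\tau)^{-1/2}(\mathbf e_i-\mathbf e_j)$, where the $\mathbf e_i$ are the coordinate vectors. Then $|v_{ij}|^2\le R$, $\sum\bar A_{ij}v_{ij}v_{ij}^\T\preceq I$, and $\e(A)$ is the norm of
\[
X=\sum(A_{ij}-\bar A_{ij})v_{ij}v_{ij}^\T .
\]
We have $\mu_p\le R$, and $R+\omega_p\asymp R+\max_Q\e(Q)$ by Lemma~\ref{lem:entropy}. The sum of squares in $\sigma_p$ is at most
\[
R\sum(A_{ij}+\bar A_{ij})\ip{v_{ij}}y^2\le R\big(2+|\ip y{Xy}|\big).
\]
So $\sigma_p\le C(\sqrt R+\omega_p)$, and Theorem~\ref{thm:scalar} completes the proof.
\end{proof}

\subsection{Covariance matrices}

\begin{proof}[Proof of Corollary~\ref{cor:psd}]
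The lower bound is immediate. For the upper bound, apply Theorem~\ref{thm:scalar} with exponent $2p$ to $Z_i=\e_iY_i\mathbf e_i^\T$. Then $XX^\T=\sum Y_iY_i^\T$. It remains to note that
\[
\ip x{Xy}^2\le\sum_i\ip{Y_i}x^2=\sum_i|Z_i^\T x|^2,\qquad\sum_i|Z_iy|^2\le\max_i|Y_i|^2 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:cov}]
Let $T=4\E\max_i|Y_i|^2+L^2N^{2/q}n^{1-2/q}$, so that
\begin{equation}\label{eq:T}
NL^qT^{-q/2}\le v:=n^{1-q/2}.
\end{equation}
Put $Z_i=T^{-1}\e_iY_iY_i^\T\mathbf 1\{|Y_i|^2\le T\}$. By symmetrization and \eqref{eq:max},
\[
\E\Big\|\sum_iY_iY_i^\T-NI\Big\|\le2T\Big(1+\E\Big\|\sum_iZ_i\Big\|\Big).
\]
So it suffices to show that $\E\|\sum Z_i\|\le C_q$.

Fix unit vectors $x,y$, and let $\xi_i=\ip x{Z_iy}$ and $\zeta_i=|Z_iy|^2$. Both are bounded by $1$ in absolute value. Moreover $|\xi_i|\le|\ip{Y_i}x\ip{Y_i}y|/T$ and $\zeta_i\le\ip{Y_i}y^2/T$. Since $q/2\le2$, \eqref{eq:T} gives
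\[
\sum_i\E\xi_i^2\le\sum_i\E|\xi_i|^{q/2}\le v,\qquad\sum_i\E\zeta_i^2\le\sum_i\E\zeta_i^{q/2}\le v .
\]
Minkowski's inequality gives $\E|Y|^q\le L^qn^{q/2}$. So by H\"older's inequality,
\[
\sum_i\E\zeta_i\le NT^{-q/2}\E|Y|^{q-2}\ip Yy^2\le NT^{-q/2}L^qn^{q/2-1}\le1 .
\]
By Bennett's inequality, each of $\sum\xi_i$ and $\sum\zeta_i$ deviates from its mean by more than $t$ with probability at most $2(ev/t)^t$. This is at most $1/(en)$ for a suitable $t$ depending only on $q$. Theorem~\ref{thm:bounded}, applied to $Z_i/(1+t)$ with $p=1+\log n$, completes the proof.
\end{proof}

\end{document}
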